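# A rigid fat point, and Murphy's law for Hilbert schemes of points

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The first-order deformations of $A=k[x_1,\dots,x_n]/I$ are classified by
$$T^1(A)=\operatorname{coker}\big(\operatorname{Der}(k[x],A)\to\operatorname{Hom}(I,A)\big).$$
In Ran's deformation theory of arbitrary schemes [R], this is $H^1$ of the tangent algebra of $\operatorname{Spec}A$. The algebra is *rigid* if $T^1(A)=0$.

**Previous results.** Rigid singularities exist in higher dimension [Sc], but no rigid nonreduced finite scheme was known. Greuel's survey [G] records the conjecture that there is none, and the question appears in Jelisiejew's list of open problems [J3], updated in 2026. Iarrobino–Emsalem [IE], Shafarevich [Sh] and Jelisiejew [J1] constructed local algebras that deform only to local algebras, but none of these was shown to be rigid. Aleksandrov [A] gives nonexistence results for Gorenstein algebras and almost complete intersections.

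Vakil [V] showed that many moduli spaces satisfy *Murphy's law*: every singularity type occurs on them. Here singularity types are classes of pointed schemes under the equivalence generated by smooth morphisms. The Hilbert scheme of points was left open. Erman [E] proved the law for its Hilbert function strata. Jelisiejew [J2] proved it *up to retraction* for the Hilbert scheme of points of $\mathbb A^{16}_{\mathbb Z}$.

**Theorem A.** *There is a standard graded $\mathbb Q$-algebra $A=\mathbb Q\oplus A_1\oplus A_2\oplus A_3$, with socle $A_3\ne0$, such that $T^1(A)=0$. Hence rigid nonreduced local Artin algebras exist over every field of characteristic zero.*

**Theorem B.** *Every singularity type of finite type over $\mathbb Q$ occurs on $\operatorname{Hilb}_d(\mathbb A^n_{\mathbb Q})$ for some $d$ and $n$.*

Theorem B removes the retraction from [J2] in characteristic zero, though it does not bound $n$. The algebras are very large. No computer calculation is used.

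**Outline.** The algebra is defined by a vector-valued cubic form with two summands. The first is built from two general subspaces (§2). It prevents deformations of nonzero degree, but it has moduli. The second encodes a rigid configuration of subspaces that records the coefficients of the first (§3). Quadratic relations between the two summands then remove the moduli.

The configuration uses von Staudt's method of joins and intersections. The paired sets of variables in §4 resemble the frames of [J2].

**Conventions.** The field $k$ has characteristic zero. All choices except the family $\mathfrak X$ of §3 are made over $\mathbb Q$. A *column* of a multilinear map is a linear map obtained by fixing all arguments but one.

## 2. Two general subspaces

**Lemma 1.** *Fix $n,r$ and $\mu<1-\frac{n+r-1}{rn}$. Let $\nu$ be large and let $L\subset\operatorname{Hom}(k^n,k^\nu)$ be a general subspace of dimension at most $\mu n\nu$. Then no nonzero $r$-linear map $(k^n)^r\to k^\nu$ has all its columns in $L$.*

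*Proof.* Work over $\mathbb C$. Suppose $\omega:(\mathbb C^n)^{\otimes r}\to\mathbb C^\nu$ has rank $a>0$ and its columns span a space of dimension $c$. To compare $a$ and $c$, replace $\omega$ by the orthogonal projection with the same kernel.

For $\sigma_i\in(\mathbb C^n)^{\otimes(r-1)}$, let $\sigma_i[v]$ be obtained by inserting $v$ in slot $i$. The linear map
$$(\sigma_1,\dots,\sigma_r)\mapsto\Big(v\mapsto\omega\big(\textstyle\sum_i\sigma_i[v]\big)\Big)$$
has rank $c$ and squared Hilbert–Schmidt norm $ra$. Its squared operator norm is at most $n+r-1$, because, summing over an orthonormal basis,
$$\sum_v\Big\|\sum_i\sigma_i[v]\Big\|^2\le n\sum_i\|\sigma_i\|^2+\sum_{i\ne j}\|\sigma_i\|\|\sigma_j\|.$$
Thus $ra\le c(n+r-1)$.

The maps with given $(a,c)$ form a family of dimension at most $a\nu+n^{2r}$. Containing the columns of one of them imposes at least $c(1-\mu)n\nu$ conditions on $L$. For large $\nu$ the second number is larger. ∎

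Let $H^\flat$ and $H_2$ be based spaces of dimension $100$. Let $H^\sharp$ have basis $e_1,e_2,e_3,f_1,f_2,f_3$. Put
$$H_1=H^\flat\oplus H^\sharp,\qquad W=H_1\otimes H_2,\qquad W^+=W\oplus k,$$
$$\Theta_0=W^+\oplus W^+\oplus W,\qquad\Theta=\Theta_0\oplus\Theta_0.$$
We write the factors of $W$ in either order. For $w\in H_i$ and $\{i,j\}=\{1,2\}$, put $W_w=w\otimes H_j$. For a linear map $u$ on $W$, put $wu=u(w\otimes\cdot)$.

Let $\mathcal B$ consist of the basis vectors of $H^\flat$ and $H_2$, together with one difference for each pair of these vectors lying in the same space.

Let $C$ be a space whose dimension $\nu$ is a large multiple of $10$. Fix a subspace $Z\subset C$ that is the direct sum of the following.

* The space $Z_0=\bigoplus\Theta\otimes(x,y,z)$, summed over all triples of basis vectors of $H_1$ except $(e_1,e_2,e_3)$.
* The images of some *test maps* $u:W\to C$. There are two with kernel $W_w$ for each $w\in\mathcal B$, and one injective test map $u_*$.

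Put $\mathcal P=\Theta\oplus C$. The *tag* of $(\theta,\beta)\in\mathcal P$ is $\theta$. Fix an injection $\iota:\Theta_0\to C$ and define subspaces of $\mathcal P$ by
$$S_1=\{(\theta,0,0)\},\qquad S_2=\{(0,\theta,0)\},\qquad S_3=\{(\theta,\theta,\iota\theta)\}\qquad(\theta\in\Theta_0).$$
Call a subspace $S\subset\mathcal P$ *admissible* if $(S+S_i)\cap C=0$ for $i=1,2,3$.

Define $T:\mathcal P\to\operatorname{Hom}(H_1^{\otimes3},C)$ on basis triples by
$$T(\theta,\beta)(e_1,e_2,e_3)=\beta,\qquad T(\theta,\beta)(x,y,z)=\theta\otimes(x,y,z)\ \text{ otherwise}.$$
A *position* $\kappa$ consists of one open slot and basis vectors in the other two. Write $\kappa(R)$ for the corresponding column of a trilinear map $R$, and put $\kappa(P)=\kappa(T(P))$. Five positions are *exceptional*:
$$\varepsilon_1=(\cdot,e_2,e_3),\quad\varepsilon_2=(e_1,\cdot,e_3),\quad\varepsilon_3=(e_1,e_2,\cdot),\quad o_1=(\cdot,f_2,f_3),\quad o_3=(f_1,f_2,\cdot).$$
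The others are *ordinary*. Note that $\kappa(P)|_{H^\flat}$ depends only on the tag of $P$.

Choose general subspaces $L_i^0\subset\operatorname{Hom}(H_i,C)$ of dimension $\frac35\nu\dim H_i$. They satisfy the following open conditions.

* **(G1)** They inject into $\operatorname{Hom}(H^\flat,C/Z)$ and $\operatorname{Hom}(H_2,C/Z)$. No nonzero trilinear map to $C/Z$, with each argument in $H^\flat$ or $H_2$, has all its columns in these images.
* **(G2)** $L_i^0\otimes H_j^*+H_i^*\otimes L_j^0=\operatorname{Hom}(H_i\otimes H_j,C)$ for all $i,j$.
* **(G3)** $L_i^0\otimes H_j^*+\{w,w'\}^\perp\otimes L_j^0=\operatorname{Hom}(W,C)$ for $i\ne j$ and distinct $w,w'\in\mathcal B\cap H_i$.

We check that each condition is nonempty. For (G1), identify $H^\flat$ with $H_2$, take one image inside the other, and use Lemma 1 with $r=3$, $\mu=0.65$. For (G2) with $i=j$, apply Lemma 1 to $(L_i^0)^\perp$ with $r=2$, $\mu=0.4$. The case $i\ne j$ follows from (G3).

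For (G3), split $C=C_1\oplus C_2$ into halves and write $H_i=kw\oplus kw'\oplus H''$. Take $L_j^0\supset\operatorname{Hom}(H_j,C_2)$ and $L_i^0\supset\operatorname{Hom}(kw\oplus kw',C)\oplus\operatorname{Hom}(H'',C_1)$.

With $u$ running over the test maps, put
$$L_1=L_1^0+\sum_uH_2u+\sum_{\kappa\text{ ordinary}}\kappa(\mathcal P)+\sum_i\varepsilon_i(S_i),\qquad L_2=L_2^0+\sum_uH_1u.$$
Let $U\subset\operatorname{Hom}(W,C)$ be the space of bilinear maps whose columns lie in $L_1$ and $L_2$. It contains the test maps. Let $L_1^i(S)$ be the sum of $L_1$ and the spaces $\kappa(S)$, for $\kappa$ exceptional with open slot $i$.

**Lemma 2.**

(a) *For distinct $w,w'\in\mathcal B\cap H_i$ and $j\neq i$, the map $U\to L_j\oplus L_j$, $u\mapsto(wu,w'u)$, is onto.*

(b) *Evaluation $L_i\to C$ at any nonzero vector is onto.*

(c) *If $0\ne z\in W$, then $\dim U(z)>\dim W$.*

*Proof.* (a) Choose an element of $H_i^*\otimes L_j$ with the prescribed values, and take its first summand in (G3).

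(b) If $0\ne\lambda\in C^*$ kills $L_i(x)$, then $x\otimes x\otimes\lambda$ contradicts (G2).

(c) There are $20201$ test maps, with independent images, and at most four kill $z$. On the other hand, $\dim W=10600$. ∎

Let $\hat L_1$ be the restriction of $L_1+\sum_\kappa\kappa(\mathcal P)$ to $H^\flat$, and let $\hat L_2=L_2$. A superscript $\sigma$ denotes a permutation of the three arguments.

**Lemma 3.**

(a) *The sum defining $L_2$ is direct, and restriction gives*
$$\hat L_1\cong L_1^0\oplus\bigoplus_uH_2u\oplus\bigoplus_\kappa\kappa(\Theta),\qquad\kappa(\Theta)\cong\Theta.$$
*In particular, $L_1^i(S)$ restricts injectively to $H^\flat$ when $S$ is admissible.*

(b) *Let $R$ be trilinear, with each argument in $H^\flat$ or $H_2$, and with all columns in the $\hat L_i$. If some argument is in $H_2$, then $R=0$. Otherwise $R=\sum_\sigma T(\theta_\sigma)^\sigma$ for unique $\theta_\sigma\in\Theta$.*

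(c) *$\hat L_1$ contains no map of rank one.*

*Proof.* (a) By (G1) and the decomposition of $Z$, only the spaces $\kappa(\Theta)$ need attention. Evaluate $\sum\kappa(\theta_\kappa)$ at a basis vector $x\in H^\flat$ that does not occur in a given $\kappa$. The triple obtained by inserting $x$ in $\kappa$ has coefficient $\theta_\kappa$. This proves (a). It also shows that a nonzero sum vanishes on at most two basis vectors of $H^\flat$.

(b) By (G1), $R$ takes values in $Z$ and its columns have no $L_i^0$-part. So we can treat the summands of $Z$ separately.

Consider $\operatorname{im}u$. Two arguments lie in the same space. Fixing the third gives
$$R(x,x')=u(x\otimes y(x'))=u(x'\otimes y'(x)).$$
For general $x,x'$ this forces both sides to vanish.

Consider $Z_0$. For distinct basis vectors $x,y,z$, only permutations of $(x,y,z)$ can occur in $R(x,y,z)$. By the proof of (a), their coefficients do not change when one argument is changed, so they are constants $\theta_\sigma$. After subtracting $\sum T(\theta_\sigma)^\sigma$, the map vanishes on distinct triples. Two applications of the last sentence of the proof of (a) show that it vanishes identically.

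(c) An element $\xi\otimes\beta$ would give the solution $\xi^{\otimes3}\otimes\beta$ in (b). ∎

**Lemma 4.** *Let $S$ be admissible, $\beta\in C$, and $R:H_1^{\otimes3}\to C$. Suppose that*
$$\kappa(R)\in L_1^i(S)+(H^\sharp)^*\otimes\beta$$
*for every ordinary $\kappa$, where $i$ is its open slot. Then for some $P\in\mathcal P$ the map $R-T(P)$ vanishes on $(H^\flat)^3$ and takes values in $k\beta$.*

*Proof.* By Lemma 3(a) and (c), an element of the displayed space that maps $H^\flat$ into $k\beta$ lies in $(H^\sharp)^*\otimes\beta$.

By Lemma 3(b), $R=\sum T(\theta_\sigma)^\sigma+R_0$ with $R_0$ zero on $(H^\flat)^3$. The map $R_0$ satisfies the hypothesis at each position containing a vector of $H^\flat$. Applying the first sentence twice, we see that $R_0$ takes values in $k\beta$ whenever one argument is in $H^\flat$.

A permutation $\sigma\ne1$ carries some $o_j$ to an ordinary position $\kappa$ with open slot $i\ne j$. The restriction $\kappa(R_0)|_{H^\flat}$ lies in $\hat L_1$ and has rank at most one, so it is zero. Therefore $\theta_\sigma$ is the $o_j$-component of $\kappa(R)|_{H^\flat}$. This vanishes by hypothesis.

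Thus $R_0$ satisfies the hypothesis at all ordinary positions, and those columns take values in $k\beta$. Every basis triple except $(e_1,e_2,e_3)$ lies in an ordinary column. Absorb the remaining value into $P$. ∎

## 3. A rigid configuration

Choose injective maps $u_1,\dots,u_m\in U$ such that those of odd index span $U$, and so do those of even index.

Let $\tau_0,\tau_1:W^+\to\Theta$ and $\tau:W\to\Theta$ be the three inclusions into $\Theta_0$, followed by $\theta\mapsto(\theta,-\theta)$. Read the index of $\tau_j$ modulo $2$. Extend $\tau$ and the $u_j$ by zero on $k\subset W^+$. For general $\chi_j:W^+\to C$, put
$$a_j=(\tau_j,\chi_j),\qquad a_j'=(\tau_j,\chi_j+u_j),\qquad c_j=a_j(1)=a_j'(1),$$
$$\Gamma_j=\operatorname{im}a_j,\qquad\Gamma_j'=\operatorname{im}a_j',\qquad\Delta_j=\operatorname{im}(a_j'+\tau).$$
By generality,
$$(\Gamma_i+\Gamma_i')\cap(\Gamma_j+\Gamma_j')\subset C\qquad(i\ne j).\tag{1}$$
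Below, *points* and *lines* are subspaces of $\mathcal P$ of dimension one and two.

**Lemma 5.** *There are a basis $P_0,\dots,P_n$ of $\mathcal P$ and a finite set $\mathfrak G$ of admissible points and lines, none containing any $c_j$, with the following properties.*

1. *Each of $\Gamma_j,\Gamma_j',\Delta_j,\operatorname{im}\tau,S_i$ is spanned by points of $\mathfrak G$.*
2. *$\mathfrak G$ contains the points $P_i$ and $P_0+P_i$ and the lines $P_0P_i$. These lines meet each $S_l+C$ in zero.*
3. *Every member of $\mathfrak G$ is obtained from the points in 2 by repeatedly joining two points and intersecting two lines, within $\mathfrak G$.*

*Proof.* Choose spanning points $P$ for 1, avoiding the $c_j$. They are admissible. Choose the basis generally. Then the lines $P_iP_l$ are admissible and miss the $c_j$. So do the lines joining $P_0$ to a chosen point $P$, to $P_i$, or to $P_i-P_l$, where $i,l\geq1$. This remains true when $P_0$ is replaced by any rational point of a small box $P_0+\sum_{i\ge1}[0,\delta]P_i$.

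Through each chosen $P$ take two lines, each containing two rational points of the box. After dividing $P_1,\dots,P_n$ by a large integer, those box points have the form $x=P_0+\sum n_iP_i$ with integers $n_i\ge0$. It remains to construct all such points of the box.

First, $P_i-P_l$ is the intersection of $P_iP_l$ with the line joining $P_0+P_i$ to $P_0+P_l$. Now induct on $\sum n_i$. If $n_i,n_l>0$ with $i\ne l$, intersect the line joining $x-P_i$ to $P_i$ with the line joining $x-P_l$ to $P_l$. If only $n_i$ is positive, intersect $P_0P_i$ with the line joining $x-P_i+P_l$ to $P_i-P_l$. ∎

Let $\Pi\subset\mathcal P$ be a general three-dimensional subspace. It meets trivially every member of $\mathfrak G$, every $S_i+C$, and $\operatorname{im}\tau_0+\operatorname{im}\tau_1+\operatorname{im}\tau+C$. Let $\mathfrak X$ be a finite set of nonzero $k$-subspaces of $\Pi$. **For Theorem A, take $\mathfrak X=\varnothing$.** Put
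$$\mathfrak S=\mathfrak G\cup\{\Gamma_j,\Gamma_j',\Delta_j,\operatorname{im}\tau\}_j\cup\mathfrak X.$$

A *module* (a Kronecker module) is a pair $M=(D_M,J_M)$ with $J_M\subset D_M\otimes\mathcal P$. A morphism is a linear map on the spaces $D$ that carries $J$ into $J$. Define
$$M(S)=(k,S),\qquad N_j=\big(kp\oplus kp',\ \operatorname{im}(p\otimes a_j'+p'\otimes\tau)\big).$$
Let $D_{M_0}$ be spanned by $p_j,p_j'$ for $1\le j\le m$, with the single relation $\sum p_j'=0$. Let $J_{M_0}$ be spanned by the images of the maps $p_j\otimes a_j$ and $p_j\otimes a_j'+p_j'\otimes\tau$. Comparing coefficients shows that its elements with zero tag are exactly
$$\ell(z)=\sum_jp_j\otimes(0,u_j(z)),\qquad z\in W.$$
Put
$$N=\bigoplus_{S\in\mathfrak S}M(S)\oplus\bigoplus_jN_j,\qquad M=N\oplus M_0.$$
For each displayed summand of $N$, the coefficients in $\mathcal P$ span an admissible subspace. We also have:

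**(M)** *For each displayed summand $N'$ of $N$, there is at most one $j$ for which some morphism $N'\to M_0$ has a nonzero $p_j$-component.*

Indeed, such a component carries $J_{N'}$ into $\Gamma_j+\Gamma_j'$. For $N'=M(S)$ this means $S\subset\Gamma_j+\Gamma_j'$. For $N'=N_i$, comparing tags gives $\Gamma_i'\subset\Gamma_j+\Gamma_j'$. Now use (1).

Set
$$E=D_M^*\oplus\operatorname{Hom}(N,M)\oplus J_N\oplus k^5,\qquad\Phi(v,\varphi,l)=v(\varphi l).$$
We regard $\Phi$ as a map $E^{\otimes3}\to\mathcal P$ by projecting the $i$th argument to the $i$th summand. Leaving slot $i$ open gives $\Phi_i:E\otimes E\to E^*\otimes\mathcal P$. Let $J_i$ be its image. Then $J_1=J_M$ and $J_3\cong D_N^*$. Endomorphisms act on multilinear maps by the Leibniz rule.

A *motion* is a family of linear maps $\gamma_S:S\to\mathcal P$, for $S\in\mathfrak X$, such that $\gamma_S\equiv\gamma_{S'}|_S\pmod{S'}$ whenever $S\subset S'$. It defines $\Psi_\gamma(v,\varphi,l)=v(\varphi\gamma l)$, where $\gamma$ is zero on the other summands.

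**Lemma 6.** *Suppose $\Psi:E^{\otimes3}\to\mathcal P$ satisfies*

(i) *$\Psi_i(\ker\Phi_i)\subset J_i$ for $i=1,3$;*

(ii) *$\operatorname{tag}\Psi_1(\omega)\in\operatorname{tag}J_1$ whenever $\Phi_1(\omega)\in\ell(W)$.*

*Then $\Psi=\Lambda\Phi+\zeta\Phi+\Psi_\gamma$, where $\Lambda\in\operatorname{End}\mathcal P$ preserves $C$, $\zeta\in\operatorname{End}E$, and $\gamma$ is a motion.*

*Proof.* By (i), there are linear maps $\alpha:J_M\to E^*\otimes\mathcal P$ and $\gamma:E\to D_N\otimes\mathcal P$ such that
$$\Psi(\cdot,\varphi,l)\equiv\alpha(\varphi l)\pmod{J_M},\qquad\Psi(\cdot,\varphi,l)=\varphi\gamma(l)+\psi_\varphi(l).\tag{2}$$
Here $\psi_\varphi\in\operatorname{Hom}(D_N,E^*)$, and projections to the summands of $E$ are understood. By subtracting a term $\zeta\Phi$ we can change $\alpha$ by any map induced by $D_M\to E^*$, and $\gamma$ by any map $E\to J_N$.

We use the additive bifunctor
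$$\operatorname{Ext}(M',M'')=\frac{\operatorname{Hom}(J_{M'},D_{M''}\otimes\mathcal P)}{\operatorname{Hom}(J_{M'},J_{M''})+\operatorname{Hom}(D_{M'},D_{M''})}.$$
By (2), $\alpha\varphi=\varphi\gamma$ in $\operatorname{Ext}(N,(E^*,J_M))$ for every morphism $\varphi:N\to M$. Projecting to $N$ shows that the class of $\gamma$ in $\operatorname{Ext}(N,N)$ commutes with $\operatorname{End}N$. It is therefore block diagonal, and its blocks $\gamma_S\in\operatorname{Hom}(S,\mathcal P/S)$ are compatible with inclusions.

*Removing $\gamma$.* Subtract a term $\Lambda\Phi$ so that $\gamma$ vanishes at the points $P_i$. It then vanishes on the lines $P_0P_i$. Adding a diagonal map to $\Lambda$ makes it vanish at the points $P_0+P_i$ too. Vanishing passes to joins and intersections, so Lemma 5 gives $\gamma_S=0$ for all $S\notin\mathfrak X$. Subtract a motion to remove the other $\gamma_S$.

Write the block of $N_j$ as a pair of maps $\gamma',\gamma'':W^+\to\mathcal P$. Consider the morphisms from $N_j$ to $M(\Gamma_j')$, $M(\operatorname{im}\tau)$ and $M(\Delta_j)$ that send $(p,p')$ to $(1,0)$, $(0,1)$ and $(1,1)$. They show that, modulo $ka_j'+k\tau$, the maps $\gamma'$, $\gamma''$, $\gamma'+\gamma''$ take values in $\Gamma_j'$, $\operatorname{im}\tau$, $\Delta_j$ respectively. After a change by $\operatorname{End}D_{N_j}$ this holds exactly, which says that $(\gamma',\gamma'')$ takes values in $J_{N_j}$. So we may assume $\gamma|_{J_N}=0$.

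For $l$ in the other summands of $E$, formula (2) with $\varphi$ the inclusion gives $\gamma(l)\in J_N$. So we may assume $\gamma=0$.

*Removing $\alpha$.* Now all the classes $\alpha\varphi$ vanish. We can thus remove $\alpha|_{J_N}$. There are also $\xi_j,\xi_j',\xi_j''\in E^*$ such that, modulo $J_M$,
$$\alpha(p_j\otimes a_j'+p_j'\otimes\tau)\equiv\xi_j\otimes a_j'+\xi_j'\otimes\tau,\qquad\alpha(p_j\otimes a_j)\equiv\xi_j''\otimes a_j.$$
We are free to change $(\xi_j,\xi_j')$ by a morphism $N_j\to M$, and $\xi_j''$ by a morphism $M(\Gamma_j)\to M$.

Evaluating at $1\in W^+$ gives $(\xi_j-\xi_j'')\otimes c_j\in J_M$. The forms $\xi$ with $\xi\otimes c_j\in J_M$ are spanned by $p_j$, by $p\in D_{N_j}$, and by the generators of $M(\Gamma_j)$, $M(\Gamma_j')$, $M(\Delta_j)$. Each is supplied by one of the allowed morphisms. So we may assume $\xi_j''=\xi_j$.

Put $\xi=\sum\xi_j'$ and $\Lambda_0=\operatorname{tag}\Lambda|_C$. Hypothesis (ii) now reads
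$$\xi\otimes\tau(z)+\sum_jp_j\otimes\Lambda_0u_j(z)\in\operatorname{tag}J_M\qquad(z\in W).$$
Take the $p_j$-components for all $j$ of one parity. They show that $\Lambda_0u$ is a multiple of $\tau$ modulo $\operatorname{im}\tau_j$, for every $u\in U$. The multiple is zero if $u$ has a kernel, and such $u$ span $U$ by Lemma 2(a). Since $U(W)=C$, we get $\Lambda_0(C)\subset\operatorname{im}\tau_0\cap\operatorname{im}\tau_1=0$.

Hence $\xi\otimes\tau(W)\subset\operatorname{tag}J_M$. Inspecting the summands, $\xi$ is a combination of the $p_j'$ and the generator $x$ of $M(\operatorname{im}\tau)$. We may change $(\xi_j,\xi_j',\xi_j'')$ by $(p_j,p_j',p_j)$ and by $(0,x,0)$, so we may assume $\xi=0$. Then $p_j\mapsto\xi_j$, $p_j'\mapsto\xi_j'$ is well defined on $D_{M_0}$, and we can remove $\alpha$.

Finally, (2) now says $\psi_\varphi(J_N)\subset J_M$. The space $J_N$ lies in no $D'\otimes\mathcal P$ with $D'\subsetneq D_N$, so $\psi_\varphi$ is a morphism $N\to M$. Thus $\Psi=\zeta\Phi$ with $\zeta(\varphi)=\psi_\varphi$. ∎

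## 4. The algebra

Choose a basis of $E$ adapted to all the direct sums above. On $D_{M_0}^*$ use the basis dual to $p_1,\dots,p_m,p_2',\dots,p_m'$. Call the basis vectors *sites*, and call the five in $k^5$ *free*. Let $s_j$ be the site dual to $p_j$. Put
$$X=H_1\otimes E,\qquad Y=H_2\otimes E^*,\qquad V=X\oplus Y,\qquad V^\flat=(H^\flat\otimes E)\oplus Y.$$
A subscript $s$ denotes the copy at the site $s$. Define a symmetric pairing $V\times V\to W$, zero on $X\times X$ and $Y\times Y$, by $\langle x_s,y_{s'}\rangle=\delta_{ss'}\,x\otimes y$.

Put $v_j=(e_1)_{s_j}$. Let $\pi:V\to U$ send $v_j$ to $u_j$ and all other basis vectors to zero. Put
$$K=\ker\pi\supset V^\flat,\qquad K_w=\{a\in V:w\pi(a)=0\}.$$
By Lemma 2(a), $K_w+K_{w'}=V$ for distinct $w,w'\in\mathcal B\cap H_i$.

For $Q:V\to\operatorname{Hom}(W,C)$, define
$$\{Q\}(a,b,c)=Q(a)\langle b,c\rangle+Q(b)\langle a,c\rangle+Q(c)\langle a,b\rangle.$$
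A map $E^{\otimes3}\to\operatorname{Hom}(H_1^{\otimes3},C)$ is a trilinear map on $X$. Square brackets denote its sum over the six orders of the arguments, extended by zero on $Y$. Our cubic form is
$$\boxed{F=\{\pi\}+[T\Phi]\ :\ \operatorname{Sym}^3V\to C.}$$
Let $L\subset\operatorname{Hom}(V,C)$ be the span of its columns. Define
$$A=k\oplus V\oplus L\oplus C,\qquad a\cdot b=F(a,b,\cdot),\qquad a\cdot l=l(a)\qquad(a,b\in V,\ l\in L).$$

Put $L_X=L_1\otimes E^*$ and $L_Y=L_2\otimes E$. For $z\in W$ put $\pi^z=\pi(\cdot)(z)=\varepsilon_1(\ell(z))$, and let $L_\pi\cong W$ be the space of these maps.

The columns of $\{\pi\}$ lie in $L_X+L_Y+L_\pi$. A column of $[T\Phi]$ at two basis vectors is a sum of six terms $\kappa(\Phi_i(s\otimes s'))$. At most one is exceptional, and the others lie in $L_X$. By Lemma 2(a), $Y\cdot V=L_X+L_\pi$ and $V^\flat\cdot V=L_X+L_Y+L_\pi$. Therefore
$$L=L_X+L_Y+\sum_{i=1}^3\varepsilon_i(J_i)+o_1(J_1)+o_3(J_3).$$
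By Lemma 2(b), $A$ is generated by $V$. Write $A=\operatorname{Sym}V/I$. Multiplying by $V^\flat$ shows that no nonzero element of $V$ lies in the socle, so the socle is $C$.

**Lemma 7.** *Let $l\in L$.*

(a) *If $l$ vanishes on $V^\flat$, then $l\in L_\pi$.*

(b) *Suppose $l$ agrees on $V^\flat$ with $\kappa(\mu)$, where $\kappa$ is exceptional and $\mu\in E^*\otimes\mathcal P$. Then $l\in\kappa(\mu')+L_\pi$ for some $\mu'$ with the same tag as $\mu$. If $\kappa=o_i$, we can take $\mu'\in J_i$.*

(c) *Let $V'$ be $K$ or $Y$. If $l(V')\subset\operatorname{im}u$ for a test map $u$, then $l=u\langle\eta,\cdot\rangle$ on $V'$ for some $\eta\in V$.*

*Proof.* In (a), Lemma 3(a) gives $l=\sum\varepsilon_i(\mu_i)$, where $\mu_i\in J_i+E^*\otimes S_i$ has zero tag. By admissibility, only the part of $\mu_1$ on $D_{M_0}^*$ can be nonzero. The tags occurring in $M_0$ are independent of $S_1$, so $\mu_1\in\ell(W)$.

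For (b) and (c), take the corresponding component in Lemma 3(a) at each site. Then apply (a) to the difference; for $V'=Y$ this last step is not needed. ∎

In the next lemma, $(H,H')$ is $(H^\flat,H_2)$ or $(H_2,H_1)$. The hypotheses are imposed for all $w\in\mathcal B\cap H$. The map $B:H\times V\times V\to C$ is trilinear and symmetric in its last two arguments.

**Lemma 8.**

(a) *Let $V'=K$, or let $V'=Y$ and $H=H_2$. Let $g:H\times V'\to W$ be bilinear. Suppose $u\circ g(w,\cdot)\in L|_{V'}$ for a test map $u$ with kernel $W_w$. Then*
$$g(w,b)=w\otimes\xi b+\langle\eta w,b\rangle$$
*for linear maps $\xi:V'\to H'$ and $\eta:H\to V$.*

(b) *If $B(w,K_w,\cdot)\subset L_\pi$, there is a unique linear $\xi:V\to H'$ with*
$$B(w,a,b)=\pi(a)(w\otimes\xi b)+\pi(b)(w\otimes\xi a).$$

(c) *If $B(w,K_w,\cdot)\subset L$ and $B(w,V^\flat,V^\flat)=0$, there are linear $\xi,\eta$ with*
$$B(w,a,b)=\pi(a)\big(w\otimes\xi b+\langle\eta w,b\rangle\big)+(a\leftrightarrow b).$$

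*Proof.* (a) Lemma 7(c) gives $g(w,\cdot)=w\otimes\xi_w+\langle\eta_w,\cdot\rangle$ for $w\in\mathcal B\cap H$. For basis vectors $w\ne w'$, it follows that
$$w\otimes\xi_w-w'\otimes\xi_{w'}-(w-w')\otimes\xi_{w-w'}=\langle\eta,\cdot\rangle\quad\text{on }V'$$
for some $\eta$. The values lie in $W_w+W_{w'}$, so we can take $\eta$ to be a combination of the $w_s$ and $w_s'$. Hence $\xi_w-\xi_{w'}$ is a combination of the projections $V'\to H'_s$. Such a combination can be absorbed into $\eta_w$. We can therefore make $\xi_w$ the same for all basis vectors and extend linearly.

(b) For $a\in K_w$ write $B(w,a,\cdot)=\pi^{g(a)}$. Then $\pi(a)g(b)=\pi(b)g(a)$ on $K_w$. First take for $\pi(a),\pi(b)$ the two test maps with kernel $W_w$. Their images are independent, so $g(b)\in W_w$. Keeping this $b$ and varying $a$ gives $g(a)=w\otimes\xi_w(a)$ for all $a\in K_w$.

Let $w\ne w'$ be basis vectors. Comparison with $w-w'$ shows that $\xi_w=\xi_{w'}$ on $K_w\cap K_{w'}$, so they glue to a map $\xi$ on $V$. Subtract the corresponding expression from $B$. Now $B(w,K_w,\cdot)=B(w',K_{w'},\cdot)=0$.

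Write $\xi''$ for the new $\xi_{w-w'}$. For $a\in K_{w-w'}$ we have
$$B(w,a,b)=(w\pi(b))(\xi''a).$$
Indeed, this holds for $b\in K_{w'}$ and for $b\in K_w$, hence for all $b$. By symmetry,
$$(w\pi(b))(\xi''a)=(w\pi(a))(\xi''b)\qquad(a,b\in K_{w-w'}).$$
If $\xi''a\ne0$, the left side runs through all of $C$ as $b$ varies, by Lemma 2(a) and (b). The right side stays in a space of dimension at most $106$. Hence $\xi''=0$, and $B(w,\cdot,\cdot)=B(w',\cdot,\cdot)=0$.

The same rank argument shows that the formula for a single $w$ determines $\xi$. So one $\xi$ works for all basis vectors.

(c) By Lemma 7(a), $B(w,V^\flat,\cdot)\subset L_\pi$. Thus $B(w,V^\flat,K)=0$, and so $B(w,b,\cdot)=\pi^{g(w,b)}$ for $b\in K$. Part (a) applies to $g$. Extend $\xi$ to $V$ and subtract the resulting expression. The remainder vanishes on $K$, so (b) applies to it by Lemma 7(a). ∎

## 5. Deformations of degree zero

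Call a cubic form *trivial* if it equals $hF+\zeta F$ with $h\in\operatorname{End}C$ and $\zeta\in\operatorname{End}V$.

**Proposition 9.** *Suppose $G:\operatorname{Sym}^3V\to C$ satisfies $G(q,\cdot)\in L$ for all $q\in I_2$. Then $G-[T\Psi_\gamma]$ is trivial for some motion $\gamma$.*

Call a quadratic monomial in basis vectors *mobile* if its product in $A$ has a nonzero exceptional term coming from $\mathfrak X$. For use in §7, note that only Step 4 below uses relations involving mobile monomials.

*Proof.* Scaling $X_t$ and $Y_t$ inversely at the five free sites $t$ gives a torus action that fixes $F$. We may assume that $G$ is a weight vector. Its weight is then zero at some free site $t$, which we fix. Put $V_t=X_t\oplus Y_t$ and
$$Q(a)(x\otimes y)=G(x_t,y_t,a),\qquad G'=G-\{Q\}.$$
Then $Q(V_t)=0$, and $G'$ vanishes whenever an argument lies in $V_t$.

There is a linear map $d:L\to\operatorname{Hom}(V,C)/L$ with $G(a,b,\cdot)\equiv d(a\cdot b)$. Apply this to products with $x_t$ and $y_t$, and restrict to $V_t$. We find that $Q(K)\subset U$, and that $w\pi(a)\mapsto wQ(a)$ defines linear maps
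$$d_i:L_i\to\operatorname{Hom}(H_i,C)/L_i.$$
Define $d_0$ on $L_X\oplus L_Y\oplus L_\pi$ by using $d_1,d_2$ at each site and setting $d_0(\pi^z)=Q(\cdot)(z)$. Then $d'=d-d_0$ vanishes on $L_\pi$, and
$$G'(a,b,\cdot)\equiv d'\big(\{\pi\}(a,b,\cdot)\big)+d\big([T\Phi](a,b,\cdot)\big)\pmod L.\tag{3}$$

We shall subtract trivial forms and recompute these data each time. We have
$$\zeta F=\{\pi\zeta\}+\{\pi\}_\zeta+\zeta[T\Phi],$$
where $\{\pi\}_\zeta$ is formed with the pairing $\langle\zeta a,b\rangle+\langle a,\zeta b\rangle$. In Steps 1–4 the terms being removed vanish on $V_t$, so we take $\zeta$ supported on the other sites. The term $\{\pi\zeta\}$ then changes only $Q$.

**Step 1: removing $Y$ from $G'$.** By (3), $G'(y_s,K_y,\cdot)\subset L$. Lemma 3(b) gives $G'(Y,Y,V^\flat)=0$. So $G'(a,b,\cdot)=\pi^{g(a,b)}$ for $a,b\in Y$, and Lemma 8(a) gives
$$g(y_s,b)=\xi_sb\otimes y+\langle\eta_sy,b\rangle.$$
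Compare $g(y_s,y'_{s'})$ with $g(y'_{s'},y_s)$ for independent $y,y'$. This shows that the $X_{s'}$-component of $\eta_sy$ is $\xi_{s'}(y_s)$. Thus $g(a,b)=\langle\zeta a,b\rangle+\langle a,\zeta b\rangle$ for a map $\zeta:Y\to X$. Subtracting $\zeta F$ gives $G'(Y,Y,\cdot)=0$.

By (3), the classes in $d'(L_X)$ now have representatives vanishing on $Y$. So do those in $d_0(L_X)$. Products of elements of $H^\flat\otimes E$ lie in $L_X$, so Lemma 3(b) gives $G'(Y,V^\flat,V^\flat)=0$.

Apply Lemma 8(c) to $G'(y_s,\cdot,\cdot)$, obtaining new maps $\xi_s,\eta_s$. Vanishing on $Y\times Y$ forces $\xi_s(Y)=0$ and $\eta_sy\in Y$. These maps define an endomorphism $\zeta$ preserving $X$ and $Y$. After subtracting $\zeta F$,
$$G'(Y,\cdot,\cdot)=0,\qquad d=d_0\ \text{ on }L_X.$$

**Step 2: accounting for $d_1$.** Let $P$ span a point of $\mathfrak G$. The module $M(kP)$ and its identity morphism give three sites, on which $\Phi$ has value $P$ after rescaling. Let $\delta_P:H_1^{\otimes3}\to C$ be the restriction of $G'$ to the three corresponding copies of $H_1$.

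On the $i$th copy, $L$ restricts to $L_1^i(kP)$. So for ordinary $\kappa$, formula (3) gives
$$\kappa(\delta_P)\equiv d_1\kappa(P)+\sum_{\kappa'}r_P(\kappa,\kappa')\,\kappa'(P)\pmod{L_1}.\tag{4}$$
Here the $r_P(\kappa,\kappa')$ are scalars, and $\kappa'$ runs over the exceptional positions with the same open slot as $\kappa$.

By Lemma 4 with $\beta=0$, the map $\delta_{P_0}+\delta_{P_i}-\delta_{P_0+P_i}$ lies in $T(\mathcal P)$. Its ordinary columns therefore lie in $L_1$. The elements $\kappa'(P_0),\kappa'(P_i)$ are independent modulo $L_1$, by Lemmas 3(a) and 5. Hence $r_{P_0}=r_{P_i}$.

Define a linear map $\Xi$ on $\mathcal P$ by $\Xi(P_i)=\delta_{P_i}$. Then $\Xi(P)$ satisfies (4) for every $P\in\mathcal P$, with constant $r$.

Apply Lemma 4 with $S=0$ to $\Xi(\beta)$, for $\beta\in C$. The resulting tag is linear in $\beta$. Subtracting $T$ of this tag from $\Xi$ preserves (4), and gives:

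**(P)** *For $\beta\in C$, the map $\Xi(\beta)$ vanishes on $(H^\flat)^3$. At each basis triple other than $(e_1,e_2,e_3)$, its value is a scalar times $\beta$.*

By linearity these scalars do not depend on $\beta$.

Put $G''=G'-[\Xi\Phi]$. For a quadric $q$, let $\operatorname{ex}(q)$ and $\operatorname{ex}_\Xi(q)$ be the sums of the exceptional terms in $[T\Phi](q,\cdot)$ and $[\Xi\Phi](q,\cdot)$. Since $\kappa'(J_i)\subset L$, formulas (3) and (4) give
$$G''(q,\cdot)\equiv d'\big(\{\pi\}(q,\cdot)\big)+d(\operatorname{ex}q)-\operatorname{ex}_\Xi q\pmod L.\tag{5}$$

For an exceptional $\kappa$ with open slot $i$ and entries $x,y$, put $q_\kappa(s\otimes s')=x_sy_{s'}$, and extend linearly to $E\otimes E$. Then
$$\operatorname{ex}q_\kappa(\omega)=\kappa(\Phi_i\omega),\qquad\operatorname{ex}_\Xi q_\kappa(\omega)=\kappa(\Xi\Phi_i\omega).$$
Call a monomial *ordinary* if it is not of the form $q_\kappa(s\otimes s')$.

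**Step 3: reduction to $G''=[T\Psi]$.** By (5) and Lemma 3(b), $G''$ agrees on $(V^\flat)^3$ with $[T\Psi]$ for some $\Psi:E^{\otimes3}\to\Theta$.

Lemma 8(c) applies to $(G''-[T\Psi])(x_s,\cdot,\cdot)$ for $x\in H^\flat$. As in Step 1, symmetry shows that the $Y_{s'}$-component of $\eta_sx$ is $\xi_{s'}(x_s)$. The $\xi_s$ define a map $\zeta:X\to Y$. After subtracting $\zeta F$, the form $R=G''-[T\Psi]$ vanishes whenever an argument lies in $V^\flat$.

Now (5) gives $d'=0$. It then gives $R(b,c,\cdot)\in L_\pi$ for every ordinary monomial $bc$. Absorb the values of $R$ on triples of type $(e_1,e_2,e_3)$ into the $C$-component of $\Psi$. We claim that now $R=0$.

Fix a basis vector $b\in X$. We first show that $R(v_j,b,\cdot)\in L_\pi$ for all but at most one $j$. This is clear if $v_jb$ is ordinary. Otherwise $v_jb=q_{\varepsilon_i}(s_j\otimes s)$ with $i\in\{2,3\}$. By (M), $\Phi_i(s_j\otimes s)=0$ for all but at most one $j$. For these $j$, formula (5) and Lemma 7(b) give
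$$R(v_j,b,\cdot)\in\varepsilon_i(E^*\otimes C)+L_\pi.$$
The first summand is supported on the $e_i$-coordinates, where $R(v_j,b,\cdot)$ and $L_\pi$ vanish. So it contributes nothing.

If $R\ne0$, then $R(b,c,\cdot)=\pi^z\ne0$ for some ordinary monomial $bc$. For all but at most one $j$ we obtain
$$u_j(z)=R(v_j,b,c)\in\operatorname{im}\pi(c).$$
These $u_j$ span $U$, which contradicts Lemma 2(c). We have reached the form
$$G=\{Q\}+[\Xi\Phi]+[T\Psi].\tag{6}$$

**Step 4: using the configuration.** We check the hypotheses of Lemma 6.

Let $i\in\{1,3\}$, $\Phi_i\omega=0$ and $\mu=\Psi_i\omega$. By (5), both $o_i(\mu)$ and $\varepsilon_i(\mu)$ lie in $L$. By Lemma 7(b), some $\mu'\in J_i$ has the same tag as $\mu$. By Lemma 7(a), $\varepsilon_i(\mu-\mu')\in L_\pi$. So $\mu-\mu'$ lies in $\ell(W)$ if $i=1$, and is zero if $i=3$. This proves (i).

If $\Phi_1\omega=\ell(z)$, then (5) gives $o_1(\Psi_1\omega)+o_1(\Xi\ell(z))\in L$. By (P), the second term has rank at most one at each site. So it vanishes on $V^\flat$ by Lemma 3(c). Lemma 7(b) now gives (ii).

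Thus $\Psi=\Lambda\Phi+\zeta\Phi+\Psi_\gamma$. Let $\zeta$ act on $X$ by $1\otimes\zeta$ and on $Y$ by $-1\otimes\zeta^*$. Subtract $\zeta F$ and $[T\Psi_\gamma]$; the columns of the latter at nonmobile monomials lie in $L_X$. Absorb $T\Lambda$ into $\Xi$. Since $\Lambda(C)\subset C$, property (P) persists, and
$$G=\{Q\}+[\Xi\Phi].$$

**Step 5: conclusion.** Put $h(\beta)=\Xi(\beta)(e_1,e_2,e_3)$. Given $z\in W$, choose $\omega\in\operatorname{Hom}(N,M)\otimes J_N$ with $\Phi_1\omega=\ell(z)$. The quadric $q_{\varepsilon_1}(\omega)$ has product $\pi^z$, and so does $z\in X_t\otimes Y_t$. Hence
$$Q(\cdot)(z)=\varepsilon_1(\Xi\ell(z))+l_z,\qquad l_z\in L.\tag{7}$$
For $v\in V^\flat$, the map $z\mapsto l_z(v)$ lies in $U$, by (P) and $Q(K)\subset U$. Apply Lemma 3(b) to $(x,y,v)\mapsto l_{x\otimes y}(v)$. It vanishes for $x\in H^\flat$, and hence for all $x$ by Lemma 3(a). So $l_z=\pi^{gz}$ for some $g\in\operatorname{End}W$, and
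$$Q(v_j)=hu_j+u_jg.$$

Subtract $hF$, so that $h=0$. If $u\in U$ and $yu=0$ with $y\in H_2$, then $y(ug)\in L_1$, because $d_1$ is well defined. Apply Lemma 8(a) to $(y,b)\mapsto g(b_{X_t}\otimes y)$. It gives $g=\xi\otimes1+1\otimes\eta$.

Subtract the trivial form given by $\xi$ and $\eta$ at every site. This preserves (P), makes $h$ scalar, and gives $Q(V)\subset U$. Subtract a multiple of $F$ to restore $h=0$. Now $d_1=0$, so $d(L_X)=0$.

For a point $P$ of $\mathfrak G$ we have $\delta_P=\Xi(P)$. By (4) and Lemma 4, this lies in $T(\mathcal P)$. Hence $\Xi=T\Lambda$ for a new linear map $\Lambda$. By (P) and $h=0$, we have $\Lambda(C)=0$.

If moreover $P\in S_i$, the product at the position $\varepsilon_i$ of the three sites of $P$ lies in $L_X$. So $\varepsilon_i(\Lambda P)\in L_1^i(kP)$, and Lemma 3(a) gives $\Lambda P\in S_i$. Thus $\Lambda$ preserves each $S_i$, and
$$\Lambda(\theta,\theta,\iota\theta)=\Lambda(\theta,0,0)+\Lambda(0,\theta,0)\in S_3\cap(S_1\oplus S_2)=0.$$
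Hence $\Lambda=0$ and $G=\{Q\}$.

The argument following (7) now gives $Q(a)=\pi(a)g$ for some $g$ with $Ug\subset U$. Apply Lemma 3(a) to the columns of $u_*g$. It shows that $g(x\otimes y)\in W_x\cap W_y$ for all $x,y$, so $g$ is scalar. Finally, $\{\pi\}=\zeta F$ when $\zeta$ is the projection onto $Y$. ∎

## 6. Proof of Theorem A

Let $\rho\in\operatorname{Hom}(I,A)$ be homogeneous. The ideal $I$ is generated in degrees $2,3,4$, so $\rho=0$ if its degree is at least $2$.

**Degree 1.** By (G2), every symmetric map $V\times V\to C$ has the form $g(a)(b)+g(b)(a)$ with $g:V\to L$. So $\rho$ comes from a derivation.

**Degree 0.** Extend $\rho|_{I_3}$ to $G:\operatorname{Sym}^3V\to C$. Then $G(q,\cdot)=\rho(q)\in L$ for $q\in I_2$. If $G=hF+\zeta F$, then $\rho$ comes from the derivation $\zeta$. By Proposition 9, $T^1(A)_0$ is spanned by the classes of motions.

**Degree $-1$.** Let $\Omega=\rho|_{\operatorname{Sym}^4V}$. Then
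$$\Omega(q,\cdot,\cdot)=F(\rho q,\cdot,\cdot)\qquad(q\in I_2).\tag{8}$$
As before, we may assume that $\rho$ has weight zero at a free site $t$. So $\rho$ kills $X_t^2$ and $Y_t^2$, and $\rho(y_ta)\in Y_t$ if $a\in K_y$ has no $V_t$-component.

For fixed $x$, Lemma 8(b) therefore applies to $\Omega(x_t,y_t,a,b)$. The resulting map $\xi_x$ sends each $K_y$ into $kx$. By linearity, $\xi_x(a)=\lambda(a)x$ for some $\lambda\in V^*$. Subtract the derivation $\partial_\lambda$. Then $\Omega$ vanishes whenever an argument lies in $V_t$.

It follows that $\rho(I_2)\subset K$. By subtracting elements of $X_tY_t$, we extend $\rho$ and (8) to all quadrics whose product lies in $L_\pi$. The values still lie in $K$.

We use the following observation, for $w\in\mathcal B$.

**(Z)** *If $n\in K$ and $F(n,K_w,V^\flat)=0$, then $n$ is a combination of the $w_s$.*

Indeed, choose $b$ such that $u=\pi(b)$ is a test map with kernel $W_w$. For $c\in V^\flat$ we have $F(n,b,c)\equiv u\langle n,c\rangle\pmod{Z_0}$. Hence $\langle n,V^\flat\rangle\subset W_w$, which gives (Z).

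Let $y\ne y'$ lie in $\mathcal B\cap H_2$, and put $n=\rho(y_sy'_{s'})$. For $b\in K_{y'}$ and $c\in V^\flat$,
$$F(n,b,c)=F(\rho(y_sc),y'_{s'},b)=0.$$
The same holds with $y$ and $y'$ exchanged, so $n=0$ by (Z). Hence $\Omega(Y,Y,\cdot,\cdot)=0$. This gives the following property for $H=H_2$:
$$\rho(w_sb)\in Y\qquad\text{for all }w\in\mathcal B\cap H,\ b\in K_w,\text{ and all sites }s.\tag{9}$$

We show that (9), for $H=H_2$ or $H^\flat$, implies $\Omega(H_s,\cdot,\cdot,\cdot)=0$. For $a\in K$, $b\in K_w$ and $c\in V^\flat$,
$$F(\rho(w_sa),b,c)=F(\rho(w_sb),a,c)=0.$$
By (Z), $\rho(w_sa)=\sum_r\lambda_r(a)w_r$. If $H=H^\flat$, this vanishes because it lies in $Y$. If $H=H_2$, symmetry gives
$$\langle\rho(w_sa),x_r\rangle=\langle\rho(w_sx_r),a\rangle\qquad(x\in H^\flat).$$
The space $K$ is spanned by vectors $a$ whose $X$-components all lie on one line of $H_1$. Choosing $x$ off that line gives $\lambda_r(a)=0$.

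So in both cases $\Omega(w_s,K,\cdot,\cdot)=0$. Then $\rho(w_sb)\cdot K=0$, whence $\rho(w_sb)=0$ for $b\in K_w$. Apply Lemma 8(b) to $\Omega(w_s,\cdot,\cdot,c)$. The resulting $\xi$ kills every $K_w$, so it is zero, as required.

In particular $\Omega(Y,\cdot,\cdot,\cdot)=0$. Subtracting elements of $YV$, we can now extend $\rho$ and (8) to all quadrics with product in $L_X+L_\pi$, with values in $Y$. So (9) holds for $H^\flat$ as well, and $\Omega(V^\flat,\cdot,\cdot,\cdot)=0$.

By (Z), $\rho(I_2)=0$. Hence $\Omega(q,\cdot,\cdot)=0$ whenever the product of $q$ lies in $V^\flat\cdot V$. This includes all ordinary monomials. Every quartic monomial has an ordinary quadratic factor, so $\Omega=0$. Then $\rho(I_3)\cdot V=0$, and so $\rho=0$.

**Degree at most $-2$.** Let $\rho$ have degree $-2$, and let $v\in V$. By the previous case $v\rho=\partial_\lambda$ for some $\lambda$, so $\partial_\lambda(I_2)\subset kv$. The relations $Y^2\subset I_2$ give $\lambda(Y)=0$. The relations $ay_t$, for varying free sites $t$ and $a\in K_y\cap X$ without $X_t$-component, then give $\lambda=0$.

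So $\rho$ takes values in the socle $C$. By degree it kills $I_{\le4}$, and hence is zero. In lower degrees, descending induction shows again that $\rho$ takes values in the socle, so $\rho=0$.

We have shown that $T^1(A)$ is spanned by the classes of motions. For $k=\mathbb Q$ and $\mathfrak X=\varnothing$ this gives $T^1(A)=0$. Since $T^1$ commutes with field extension, Theorem A follows. ∎

## 7. Proof of Theorem B

We use Mnëv's universality theorem in its scheme-theoretic form [V, §3], [LV]. It states that every singularity type of finite type over $\mathbb Z$ occurs on a scheme parametrizing distinct points and distinct lines of $\mathbb P^2$ with prescribed incidences and nonincidences.

Take a configuration realizing the given characteristic-zero type, and let $k$ be its residue field. Let $\mathfrak X$ consist of $\Pi$ and the corresponding subspaces of $\Pi$. Let $\mathcal Y$ be the $\mathbb Q$-scheme of families of subspaces of $\mathcal P$ with the same dimensions and inclusions as $\mathfrak X$. Near $[\mathfrak X]$ it is the product of the incidence scheme with a smooth scheme, so it has the given singularity type there.

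**The family.** Near $[\mathfrak X]$, trivialize the tautological subbundles by maps $\iota_S$. Replace $\Phi(v,\varphi,l)$ by $v(\varphi\,\iota_Sl)$ on the summands with $S\in\mathfrak X$. This gives a family of cubic forms $F_\iota$.

The nonmobile monomials have a constant span $L^\circ$ of products. Modulo $L^\circ$, the mobile monomials contribute the exceptional columns of the following parts of $J_1,J_2,J_3$:

* in $J_1$, one copy of $\operatorname{im}\iota_S$ for each $S$;
* in $J_2$, one copy of $\operatorname{im}\iota_S$ for each inclusion $S\subseteq S'$;
* in $J_3$, the line spanned by $\iota_S$ for each $S$.

These are vector bundles. Their contributions are independent at $[\mathfrak X]$, by Lemma 3(a) and $\Pi\cap(S_i+C)=0$. So the columns of $F_\iota$ span a subbundle, and we obtain a flat family of algebras. We show that it is formally versal at $[\mathfrak X]$.

Tangent vectors to $\mathcal Y$ are given by motions, so the tangent map onto $T^1(A)$ is surjective by §6. It remains to show that the configuration lifts along a small extension whenever its algebra lifts.

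**Lifting.** Let $\mathcal O'\to\mathcal O$ be a surjection of local Artin $k$-algebras with kernel $k\epsilon$. Let $\iota$ be a deformation of $\mathfrak X$ over $\mathcal O$ whose algebra lifts to $\mathcal O'$. The obstruction is homogeneous of degree zero, so there is a graded lift. Choose arbitrary lifts $\iota_S'$, and write the cubic form of the graded lift as $F_{\iota'}+\epsilon G$. Flatness gives the implication
$$F_{\iota'}(\tilde q,\cdot)=\epsilon\,l\quad\Longrightarrow\quad G(q,\cdot)+l\in L,\tag{10}$$
where $\tilde q$ is a quadric over $\mathcal O'$ with reduction $q$. We may replace $G$ by its torus-invariant part, which also satisfies (10).

Relations among nonmobile monomials lift to relations of $F_{\iota'}$, since their products span $L^\circ\otimes\mathcal O'$. So Steps 1–3 of Proposition 9 apply. Modulo trivial forms, $G$ has the form (6).

Let $x_S$ be the site dual to the generator of $M(S)$, and let $\varphi_{SS'}$ be the morphism given by $S\subseteq S'$. Put $\gamma_S(l)=\Psi(x_S,\varphi_{SS},l)$. For $l\in S\subset S'$, choose a lift $l'\in S'\otimes\mathcal O'$ and $n\in\mathcal P$ with
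$$\iota_S'l-\iota_{S'}'l'=\epsilon\,n.$$
Apply (10) to $q_\kappa(\varphi_{SS'}\otimes l-\varphi_{S'S'}\otimes l')$ for $\kappa=\varepsilon_1,o_1$. Apply it also to $q_\kappa(x_{S'}\otimes\varphi_{SS'}-x_S\otimes\varphi_{SS})$ for $\kappa=\varepsilon_3,o_3$. The first two terms of (6) contribute nothing modulo $L$. The argument for (i) in Step 4 gives
$$\Psi(x_{S'},\varphi_{SS'},l)-\gamma_{S'}(l)+n\in S',\qquad\Psi(x_{S'},\varphi_{SS'},l)-\gamma_S(l)\in S.$$
Hence $n+\gamma_S(l)-\gamma_{S'}(l)\in S'$. This says that the images of the maps $\iota_S'+\epsilon\gamma_S$ satisfy all the required inclusions. So the configuration lifts.

Thus the morphism from a neighbourhood of $[\mathfrak X]$ in $\mathcal Y$ to the stack of finite flat algebras of rank $\dim A$ is smooth at $[\mathfrak X]$. The morphism from $\operatorname{Hilb}_{\dim A}(\mathbb A^{\dim V})$ to this stack is also smooth, because algebra generators lift along nilpotent extensions. The fibre product shows that $(\mathcal Y,[\mathfrak X])$ and $(\operatorname{Hilb},[\operatorname{Spec}A])$ have the same singularity type. ∎

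## References

[A] A. G. Aleksandrov, *Deformations of commutative Artinian algebras*, Algebra i Analiz 34:6 (2022), 1–33.

[E] D. Erman, *Murphy's Law for Hilbert function strata in the Hilbert scheme of points*, arXiv:1205.0587.

[G] G.-M. Greuel, *Deformation and smoothing of singularities*, arXiv:1903.03661.

[IE] A. Iarrobino and J. Emsalem, *Some zero-dimensional generic singularities; finite algebras having small tangent space*, Compositio Math. 36 (1978).

[J1] J. Jelisiejew, *Elementary components of Hilbert schemes*, arXiv:1710.06124.

[J2] J. Jelisiejew, *Pathologies on the Hilbert scheme of points*, Invent. Math. 220 (2020); arXiv:1812.08531.

[J3] J. Jelisiejew, *Open problems in deformations of Artinian algebras, Hilbert schemes and around*, arXiv:2307.08777, version of 2026.

[LV] S. H. Lee and R. Vakil, *Mnëv–Sturmfels universality for schemes*, in *A Celebration of Algebraic Geometry*, Clay Math. Proc. 18 (2013).

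[R] Z. Ran, *Jacobi–Bernoulli cohomology and deformations of schemes and maps*, arXiv preprint, 2008.

[Sc] M. Schlessinger, *Rigidity of quotient singularities*, Invent. Math. 14 (1971).

[Sh] I. R. Shafarevich, *Deformations of commutative algebras of class 2*, Algebra i Analiz 2:6 (1990).

[V] R. Vakil, *Murphy's law in algebraic geometry: badly-behaved deformation spaces*, Invent. Math. 164 (2006); arXiv:math/0411469.
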